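\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainresult}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\M}{\overline{M}}
\newcommand{\Mst}{\overline{\mathcal{M}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The log minimal model program for $\M_5$ in the range $\alpha\le 5/9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

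\begin{abstract}
Fedorchuk and Smyth identified the log canonical model $\M_5(\alpha)$, for $3/8<\alpha\le 14/33$, with the GIT quotient of nets of quadrics in $\PP^4$. We construct $\M_5(\alpha)$ by GIT for all $3/8<\alpha\le 5/9$ and describe the semi-stable curves. There are exactly ten critical values in this range, six of which are absent from the conjectural outline of Fedorchuk and Smyth.
\end{abstract}

\maketitle

\section{Introduction}

A smooth complex curve of genus $5$ belongs to one of three classes:
\begin{enumerate}
\item[(I)] complete intersections of three quadrics in $\PP^4$;
\item[(II)] divisors in $|\O_S(1)-K_S|$ on an irreducible cubic scroll $S\subset\PP^4$, smooth or a cone;
\item[(III)] double covers $y^2=f(x_0,x_1)$ of $\PP^1$, with $f\ne0$ of degree $12$.
\end{enumerate}
Let $\U$ be the stack of all curves of these three types, singular and non-reduced ones included. Fedorchuk and Smyth \cite{FS} determined which curves of type (I) have a semi-stable net of quadrics. They proved that the resulting quotient is the log canonical model
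\[
\M_5(\alpha)=\Proj\bigoplus_{m\ge0}H^0\bigl(\Mst_5,\lfloor m(K_{\Mst_5}+\alpha\delta)\rfloor\bigr)
\]
for $3/8<\alpha\le14/33$, and that $\M_5(3/8)$ is a point. In this paper, we use all three types to carry their results up to $\alpha=5/9$. Throughout, $\alpha$ is rational.

The class $K+\alpha\delta=13\lambda-(2-\alpha)\delta$ is defined on $\U$. Call a curve \emph{$\alpha$-semi-stable} if a section over $\U$ of a positive multiple of this class does not vanish at it, and let $\U(\alpha)$ be the open substack of such curves. Since sections can be multiplied, the set
\[
I(C)=\{\alpha\in(3/8,5/9) : C\in\U(\alpha)\}
\]
is an interval. Its endpoints are governed by the curves of type (II) in Table \ref{table}. We write a curve on the smooth scroll as a plane quintic singular at $[0:0:1]$, and a curve on the cone as an octic in $\PP(1,1,3)$:
\begin{equation}\label{E:scroll}
F=z^3f_2+z^2f_3+zf_4+f_5,\qquad\text{respectively}\qquad F=w^2f_2+wf_5+f_8.
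\end{equation}
Here $f_i$ is a form of degree $i$ in $x,y$.

\begin{table}[htb]
\caption{The critical curves. The slope is $s=13/(2-\alpha_c)$, and $\mu\in\CC$ is arbitrary. The last column refers to general $\mu$.}\label{table}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|l|l|}
\hline
$\alpha_c$ & $s$ & Equation & Components or singularities\\
\hline\hline
$14/33$ & $33/4$ & $z^3xy$ & triple conic, two lines\\ \hline
$53/124$ & $124/15$ & $z^2(zx^2+y^3)$ & double conic, rational quartic\\ \hline
$25/58$ & $58/7$ & $z(zx-y^2)(zx-\mu y^2)$ & $J_{10}+A_1$\\ \hline
$47/108$ & $108/13$ & $z^3x^2+y^5$ & $E_8+A_2$\\ \hline
$11/25$ & $25/3$ & $z^2(x^3+y^3)$ & double conic, four lines\\
 & & $xz(z^2x+y^3)$ & $E_7+A_3+A_1$\\ \hline
$19/42$ & $42/5$ & $x(z^3x+y^4)$ & $E_6+A_5$\\
 & & $yz(zx^2+y^3)$ & $D_8+A_3+A_1$\\ \hline
$8/17$ & $17/2$ & $y(zx-y^2)(zx-\mu y^2)$ & $D_6+D_4+A_1$\\
 & & $w^2xy$ & double twisted cubic, two lines\\ \hline
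$1/2$ & $26/3$ & $z(zx^3+y^4)$ & $A_7+A_5$\\
 & & $w(wx^2+y^5)$ & $A_9+A_2$\\ \hline
$23/44$ & $44/5$ & $(wx-y^4)(wx-\mu y^4)$ & $A_7+A_3$\\ \hline
\end{tabular}
\end{table}

We say that $C$ \emph{specializes to row $\alpha_c$} if the closure of its isomorphism class in $\U$ contains a curve from that row.

\begin{mainresult}\label{MT1}
For every $C\in\U$, the interval $I(C)$ is closed in $(3/8,5/9)$.
\begin{enumerate}
\item Let $C$ be of type \textup{(I)}. If its net is unstable, then $I(C)$ is empty. If its net is semi-stable, then $I(C)=(3/8,\alpha_c]$ when $C$ specializes to row $\alpha_c$, and $I(C)=(3/8,5/9)$ when $C$ specializes to no row.
\item Let $C$ be of type \textup{(II)}. Then $I(C)$ is non-empty if and only if $C$ specializes to some row. The endpoints of $I(C)$ other than $5/9$ are exactly the $\alpha_c$ such that $C$ specializes to row $\alpha_c$.
\item Let $C$ be of type \textup{(III)}. Then $I(C)=[23/44,5/9)$ if $f$ has no root of multiplicity greater than $6$, and $I(C)=\{23/44\}$ otherwise.
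\end{enumerate}
\end{mainresult}

The semi-stable nets in Part (1) are listed in \cite[Main Theorem 1]{FS}. Our second result says that $\U$ contains enough curves to compactify the moduli problem.

\begin{mainresult}\label{MT2}
For every $\alpha\in(3/8,5/9]$, the model $\M_5(\alpha)$ is a GIT quotient of one of the two projective varieties $Y_1,Y_2$ defined in Section \ref{S:prelim}. Moreover:
\begin{enumerate}
\item If $\alpha\ne23/44,\,5/9$, then $\U(\alpha)$ is a smooth stack of locally planar curves, and $\M_5(\alpha)$ is its good moduli space.
\item $\M_5(23/44)$ is the normalization of the GIT quotient of the Chow variety of canonical curves of genus $5$.
\end{enumerate}
\end{mainresult}

Call $\alpha_c$ \emph{critical} if the rational map $\M_5\dashrightarrow\M_5(\alpha)$ is not independent of $\alpha$ in any neighborhood of $\alpha_c$.

\begin{mainresult}\label{MT3}
The critical values in $(3/8,5/9]$ are exactly
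\[
\frac{14}{33},\ \ \frac{53}{124},\ \ \frac{25}{58},\ \ \frac{47}{108},\ \ \frac{11}{25},\ \ \frac{19}{42},\ \ \frac{8}{17},\ \ \frac12,\ \ \frac{23}{44},\ \ \frac59 .
\]
\end{mainresult}

The conjectural outline \cite[Table 1]{FS} anticipates $14/33$, $1/2$, $5/9$ and the hyperelliptic value $23/44$ (printed there as $25/44$). The other six values do not appear in it, and the double twisted cubic occurs at $8/17$ rather than at $1/2$.

In arbitrary genus, the models with $\alpha>2/3-\epsilon$ are constructed in \cite{HH1,HH2,AFS3}; see \cite{TV} for a recent account and an approach through $\Theta$-stability. The closest precedent for our results is the treatment of $\M_4(\alpha)$, $\alpha\le5/9$, by Casalaina-Martin, Jensen and Laza \cite{CMJL}. We follow them in varying a linearization up to the Chow point. Ascher, DeVleming, Liu and Wang \cite{ADLW} completed the program in genus $4$, and described a neighborhood of the double rational normal curve in the Chow quotient in every genus. We cross the Chow point differently, using a polynomial whose extreme terms are the square of the Chow form and the discriminant of a hyperplane section. These two forms were paired by Paul \cite{Paul} in his work on the Mabuchi energy. The use of $\Gm$-characters to locate critical values comes from \cite{AFS2}.

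Our results fall short of the whole program in genus $5$: we do not treat $\alpha>5/9$, and at $23/44$ and $5/9$ we construct the model but not a stack of curves having it as good moduli space.

The paper is organized as follows. In Section \ref{S:git} we set up two GIT problems and prove that their semi-stable points are curves in $\U$ (Theorems \ref{T:Y1} and \ref{T:Y2}). In Section \ref{S:geometry} we derive Table \ref{table} and show that its curves are semi-stable. Section \ref{S:proofs} contains the proofs of the main theorems.

\section{GIT analysis}\label{S:git}

\subsection{GIT preliminaries}\label{S:prelim}
For a family $\pi$ of Gorenstein curves, put $\lambda_2=\det\pi_*\omega^2$, $\kappa=\langle\omega,\omega\rangle=\lambda_2-\lambda$ and $\delta=12\lambda-\kappa$. Then $K+\alpha\delta$ is a positive multiple of
\[
L_s=s\lambda-\delta=\kappa-(12-s)\lambda,\qquad s=13/(2-\alpha).
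\]
From now on we index stability by $s$. The range $3/8<\alpha\le5/9$ becomes $8<s\le9$.

Let $V=H^0(\PP^4,\O(1))$. A \emph{framing} of a curve $C$ is an isomorphism $V\simeq H^0(\omega_C)$. To a framed smooth non-hyperelliptic curve we attach three forms.
\begin{itemize}
\item The determinant $G\colon\bigwedge^{12}\Sym^2V\to\lambda_2$ of the multiplication map. This is the Pl\"ucker point of the net $\Lambda$ of quadrics through $C$, and it has degree $24$ in $V$.
\item The Chow form $R(h,\ell)=\langle h,\ell\rangle\in\kappa$, a polynomial of degree $16$ on $V\times V$.
\item The polynomial on $V\times V$, with values in $2\kappa$, given by
\begin{equation}\label{E:N}
N(h,\ell)=R(h,\ell)^2\prod_{h(p)=0}\bigl(1+u(p)\bigr),\qquad u=\frac{d(h/\ell)}{\ell}.
\end{equation}
\end{itemize}
The last expression is regular where $R\neq0$. At a general point of $R=0$ only one factor has a pole, and it is of order two. So $N$ is indeed a polynomial. Since $u$ has degree $-1$, the homogeneous parts of $N$ have degrees between $24$ and $32$, and the top one is $R^2$.

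Let $Y_1$ be the normalization of the closure of the set of pairs $([G],[R])$. Let $Y_2$ be the normalization of the closure of the set of points $[N]$. As in \cite{CH}, invariants give sections of multiples of $L_s$.
\begin{itemize}
\item For $41/5<s\le44/5$, put $\theta=(44-5s)/3$. An $\SL(V)$-invariant of bidegree $(n\theta,n(1-\theta))$ in $(G,R)$ is a section of
\[
n\theta(\lambda_2-\tfrac{24}5\lambda)+n(1-\theta)(\kappa-\tfrac{16}5\lambda)=nL_s.
\]
\item For $44/5\le s\le9$, a $\GL(V)$-semi-invariant of degree $n$ in $N$ and of degree $5n(24-2s)$ in $V$ is a section of $2nL_s$.
\end{itemize}
These linearizations define $s$-semi-stability on $Y_1$ and on $Y_2$. At $s=44/5$ both notions reduce to Chow semi-stability.

Given a basis of $V$, the \emph{state polytope} $\St(\cdot)\subset\mathbb R^5$ of a form is the convex hull of the multidegrees of its monomials. Thus $\St(G)=6\cdot\one-\St(\Lambda)$, where $\one=(1,1,1,1,1)$. By the numerical criterion, $s$-semi-stability means that for every basis
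\begin{equation}\label{E:HM}
\theta\St(G)+(1-\theta)\St(R)\ \text{ meets }\ \mathbb R\one,\qquad\text{respectively}\qquad(24-2s)\one\in\St(N).
\end{equation}
For a subspace $W\subset V$, let $\deg_W$ denote the degree of a form along the directions in $W$. Then \eqref{E:HM} implies, respectively,
\begin{gather}
\deg_WG\ge\tfrac{24}5\dim W\quad\text{or}\quad\deg_WR\ge\tfrac{16}5\dim W,\label{E:HM1}\\
\deg_WN>6\dim W\qquad\text{if $s<9$ and $W\ne0$}.\label{E:HM2}
\end{gather}
Only finitely many state polytopes occur. So there are finitely many chambers, and a point that is semi-stable in a chamber is semi-stable at its ends; cf.\ \cite{Tha}.

\subsection{Notation and conventions}
Every point of $Y_1$ or $Y_2$ is the limit of a family of framed smooth curves of type (I) over a punctured disc with coordinate $t$. Fix such a family. Let $\cC$ be its flat closure in $\PP^4$, with central fiber $C_0$ and cycle $Z$. Let $\Lambda,G_0,R_0,N_0$ be the limits of the net and of the three forms, up to scalars. After a base change we have birational morphisms
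\[
\widehat\X\to\X\to\cC^*\to\cC,
\]
where $\cC^*$ is the $S_2$-ification, $\X$ is the normalization and has reduced central fiber $X$, and $\widehat\X$ is regular with reduced simple normal crossing central fiber $\widehat X$. (Thus $X$ is the limit branchvariety of \cite{AK}.) The central fiber $C^*$ of $\cC^*$ is Cohen--Macaulay and generically embedded in $\PP^4$. All four central fibers are connected and have $\chi(\O)=-4$.

A \emph{branch} is a point of the normalization of $X$. Let $\Pi\subset\PP^4$ be the linear space cut out by $W\subset V$, and let $d_\Pi$ be the degree of the part of $Z$ inside $\Pi$. A \emph{$\Pi$-branch} is a branch $p$ that maps to $\Pi$ and lies on a component not mapped into $\Pi$. Let $k_p$ be the order of vanishing of $W$ at $p$, and let $k_\Pi=\sum k_p$. Mumford's formula for the Chow weight \cite[\S2]{Mum} gives
\begin{equation}\label{E:chow}
\deg_WR_0=16-2d_\Pi-k_\Pi .
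\end{equation}
For a hyperplane, the right side is $8-d_\Pi$.

We use the language of twisted differentials \cite{BCGGM}. The framing identifies the pullback of $\O(1)$ to $\widehat\X$ with $\omega(\sum o_j\widehat X_j)$ for certain integers $o_j$, and we call $o_j$ the \emph{level} of the component $\widehat X_j$. If $\eta$ generates $\O(1)$ at $p\in\widehat X_j$, let $\nu_p$ be the order of the pole of $t^{o_j}\eta|_{\widehat X_j}$ at $p$. Then $\nu_p=0$ at a smooth point of $\widehat X$, and $\nu_p=1+o_{j'}-o_j$ at a point of $\widehat X_j\cap\widehat X_{j'}$. A connected subcurve $\Omega\subset\widehat X$ satisfies
\begin{equation}\label{E:deg}
\deg\O_\Omega(1)=2p_a(\Omega)-2+\textstyle\sum\nu_q ,
\end{equation}
the sum being over the points $q\in\Omega$ where $\Omega$ meets the rest of $\widehat X$.

\subsection{Classification of limits}

\begin{lemma}\label{L:chi}
A Cohen--Macaulay curve $D$ of degree $n$, generically embedded in $\PP^4$, has $\chi(\O_D)\ge1-\binom{n-1}2$. For $n=4$, equality holds only for plane quartics.
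\end{lemma}
\begin{proof}
Replacing $D$ by its image does not increase $\chi$, and decreases it unless the two are equal. The Hilbert functions of the image and of a general hyperplane section $\Gamma$ satisfy $h_D(m)-h_D(m-1)\ge h_\Gamma(m)\ge\min(m+1,n)$. Summing over $m$ gives the bound, and equality forces $h_D(1)=3$.
\end{proof}

\begin{lemma}\label{L:conn}
If several points of $X$ lie over a point $q\in C^*$, then each of them lies on a component mapping onto a multiple component of $Z$.
\end{lemma}
\begin{proof}
These points correspond to the analytic components of $\cC^*$ at $q$. A Cohen--Macaulay germ is connected in codimension one \cite{Har}, so each of these components meets another along a curve. The surface $\cC^*$ is normal away from the multiple components.
\end{proof}

\begin{lemma}\label{L:cases}
Either $C_0$ is of type \textup{(I)} or \textup{(II)}, or one of the following holds.
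\begin{enumerate}
\item[(A)] $\Lambda\supset e\cdot\langle l_1,l_2\rangle$ for linear forms $e,l_1,l_2$, and $H=\{e=0\}$ has $d_H\ge5$.
\item[(B)] $\Lambda$ vanishes on a plane $P$ with $d_P\ge4$ and $2d_P+k_P\ge11$.
\item[(C)] The scheme $C_0$ contains a plane curve of degree at least $4$, so that $\Lambda$ vanishes on its plane.
\end{enumerate}
\end{lemma}
\begin{proof}
If the base scheme of $\Lambda$ is a curve, then it equals $C_0$, because the Hilbert polynomials agree.

Suppose that it contains a non-degenerate integral surface $S$. Since $S$ lies on three quadrics, it is a cubic scroll. The Cohen--Macaulay part of $C_0$ is a divisor on $S$ of degree $8$ and genus at least $5$. On the cone, all divisors of degree $8$ are of type (II). On the smooth scroll, a divisor of degree $8$ whose plane model has degree $m$ has genus $(-3m^2+31m-70)/2$. This is at most $5$, with equality only for $m=5$. So $C_0$ has no embedded points and is of type (II).

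If $\Lambda\supset e\cdot\langle l_1,l_2\rangle$, then $C_0\smallsetminus H$ is a subscheme of the plane $l_1=l_2=0$. Hence (A) or (C) holds.

In the remaining case, $\Lambda$ restricts to at least a pencil on every hyperplane. So the base locus is two-dimensional, its two-dimensional components are planes, and no two of these meet in a line. If there are two planes, then $\Lambda=\langle ac,\,ad+bc,\,bd\rangle$ in suitable coordinates. The base scheme is then the union of the two planes and is reduced away from their common point, so (C) holds.

If there is only one plane $P$, blow it up. The quadrics through $P$ give a very ample class $M$ with $\O(1)\cdot M^3=4$ and $M^4=5$. The part $Z'$ of $Z$ outside $P$ is bounded by the sum of the proper components of an intersection of three members of $|M|$. The refined B\'ezout theorem \cite[\S12.2]{Ful} gives $8-d_P=\deg Z'\le4$ and $16-2d_P-k_P=M\cdot Z'\le5$. This is (B).
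\end{proof}

\begin{lemma}\label{L:sep}
Suppose that $X=X_1\cup X_2$, where the image cycles $Z_1,Z_2$ have degree $4$ and no common component. Suppose that $X_2$ has only one branch $p$ on $X_1$, and that it is immersed in $\PP^4$ at $p$.
\begin{enumerate}
\item We have $\nu_p=6-2p_a(X_2)$ and $p_a(X_2)\ne2$.
\item If no multiple component of $Z_2$ meets $Z_1$, then $p_a(X_2)\le3$. In case of equality, $Z_2$ is the cycle of a plane quartic contained in $C_0$.
\item If, in addition to the hypothesis of \textup{(2)}, $Z_1$ is the cycle of a plane quartic contained in $C_0$ and $k_p=1$ for its plane, then $p_a(X_2)=3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The point $p$ is a separating node of $\widehat X$, and one side has degree $4$ and genus $p_a(X_2)$. So the formula follows from \eqref{E:deg}. The vanishing cycle at $p$ is homologous to zero, hence the limit of every form in $V$ has no residue at $p$. If $\nu_p=2$, a linear form vanishing simply at $p$ would give a simple pole.

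(2) The multiple components of $Z_1$ and $Z_2$ are disjoint, so we may normalize $\cC^*$ along those of $Z_1$ alone. The new central fiber $X_1\cup C_2'$ agrees with $X$ near $X_1$ and also has $\chi=-4$. Thus $\chi(\O_{X_2})=\chi(\O_{C_2'})$, and Lemma \ref{L:chi} applies to $C_2'$.

(3) Write $C^*=C_1\cup C_2$, with $C_i$ Cohen--Macaulay of cycle $Z_i$. By Lemma \ref{L:conn}, every point of $X$ over $C_1\cap C_2$ lies on $X_1$. Hence $C_2$ meets $C_1$ only at $p$ and is smooth there, and $C_2=C_2'$. The equations of the plane vanish on $C_1$, so $C_1\cap C_2$ has length $1$. Therefore $\chi(\O_{C_2})=-3-\chi(\O_{C_1})\le-1$. So $p_a(X_2)\ge2$, and we conclude by (1) and (2).
\end{proof}

\subsection{Unstable points of $Y_1$}

\begin{theorem}\label{T:Y1}
If $(G_0,R_0)$ is $s$-semi-stable for some $s\in(41/5,44/5]$, then $C_0$ is of type \textup{(I)} or \textup{(II)}.
\end{theorem}
\begin{proof}
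In case (A), $W=\langle e\rangle$ has $\deg_WG_0\le4$ and $\deg_WR_0\le3$, contrary to \eqref{E:HM1}. If $\Lambda$ vanishes on a plane $P$, then $\deg_WG_0\le9$, so \eqref{E:HM1} and \eqref{E:chow} give $2d_P+k_P\le9$. This excludes (B). In case (C) it forces $d_P=4$ and $k_P=1$, because $Z$ is connected.

Now let $X_1$ be the part of $X$ over $P$ and let $X_2$ be the rest. A multiple component of $Z_2$ meeting $P$ would contribute at least $2$ to $k_P$. So Lemma \ref{L:sep} shows that $p_a(X_2)=3$ and that $Z_2$ comes from a second plane quartic in $C_0$. The same argument applied to its plane gives $p_a(X_1)=3$. This contradicts $p_a(X)=5$.
\end{proof}

\begin{corollary}\label{C:U}
The stack $\U$ is smooth, irreducible and open in the stack of curves. Its non-nodal curves have codimension at least $2$.
\end{corollary}
\begin{proof}
Let $B$ be a $2\times3$ matrix of linear forms with signed minors $m_i$, let $q$ be a column of three quadrics, and let $\epsilon\in\CC$. The quadrics $m_i+\epsilon q_i$ and the two cubics $Bq$ are the Pfaffians of a skew $5\times5$ matrix. Curves of type (I) arise in this way with $\epsilon\ne0$, and curves of type (II) with $\epsilon=0$; cf.\ \cite[\S4]{FS}. So they are arithmetically Gorenstein with $\omega=\O(1)$, and they form an irreducible family in which type (II) is an irreducible divisor. The Hilbert scheme is smooth at arithmetically Gorenstein subschemes of codimension $3$ \cite{KM}. The family is open, because the conditions on $\Lambda$ in Lemma \ref{L:cases}(A)--(C) are closed and fail for types (I) and (II).

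A curve of type (III) is a reduced local complete intersection, hence unobstructed and smoothable. It is $3$-connected, so a nearby curve is either of type (III) or canonically embedded \cite[Theorem 3.6]{CFHR}. The double rational normal quartic is Chow semi-stable \cite{Kem}, so Theorem \ref{T:Y1} applies to the nearby embedded curves.

Finally, singular curves of type (I) form an irreducible divisor whose general member is nodal, and the general curves of types (II) and (III) are smooth.
\end{proof}

Let $\widetilde U$ be the smooth algebraic space of framed curves in $\U$. The map $\Omega^1\to\omega$ extends over the Cohen--Macaulay universal curve, so \eqref{E:N} defines $N$ on all of $\widetilde U$. The function $u$ is generically non-zero on a reduced component and nilpotent on a multiple one. Hence
\begin{equation}\label{E:lowest}
\text{the lowest homogeneous part of $N(C)$ has degree $32-j$,}
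\end{equation}
where $j$ is the total degree of the generically reduced components of $C$.

\subsection{Unstable points of $Y_2$}

\begin{theorem}\label{T:Y2}
If $N_0$ is $s$-semi-stable for some $s\in(44/5,9)$, then one of $\cC$, $\X$ is a family of curves in $\U$ to which the framing extends.
\end{theorem}

\begin{proof}
\emph{Step 1: negative levels.}
For general $h$, the zeros of $h$ specialize to distinct smooth points of $X$. On a component of level $o$ we have $u=t^o(u_0+\cdots)$ with $u_0\neq0$. Hence
\[
N_0=R_0^2\prod_{\text{level}\,<\,0}u_0(p)\prod_{\text{level}\,=\,0}\bigl(1+u_0(p)\bigr).
\]
By \eqref{E:HM}, $N_0$ has a part of degree greater than $30$ and a part of degree less than $32$. Therefore:
\begin{equation}\label{E:center}
\begin{gathered}
\text{the components of $X$ of negative level have total degree at most $1$,}\\
\text{and some component of $X$ has level at most $0$.}
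\end{gathered}
\end{equation}
If $X$ has a component of negative level, we call it $E$. It is a line.

Let $\Omega$ be a connected component of the part of $\widehat X$ of negative level. In \eqref{E:deg} the left side is at most $1$ and every $\nu_q$ is at least $2$. So $\Omega$ is a rational tree attached at a single point $q$, and $\nu_q=2+\deg\O_\Omega(1)$. In particular, $E$ meets the rest of $X$ at one point $x_E$. By \eqref{E:deg}, the pole order on $E$ is $3$ at $x_E$ and $0$ elsewhere. With a coordinate $T$ such that $x_E=\infty$, a form $h$ restricts to $(h_0+h_1T)\,dT$. The factor of $N_0$ contributed by $E$ is then $h_1^3=h(x_E)^3$.

Call a branch $p$ \emph{free} if its component has level $0$ and $\nu_p\le0$. By the previous paragraph there are two possibilities. Either $\nu_p=0$ and $p$ is the only branch at its point of $X$, or $\nu_p=-1$ and $p$ is the only branch at $x_E$ outside $E$.

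\smallskip
\emph{Step 2: the basic inequality.}
Let $\Pi$ be cut out by $W$. For a $\Pi$-branch $p$ outside $E$, put
\[
\epsilon_p=\begin{cases}2k_p-1+\nu_p&\text{if $p$ is free,}\\2k_p&\text{otherwise.}\end{cases}
\]
Put $\epsilon_E=4$ if $x_E$ maps to $\Pi$ but $E$ does not, and $\epsilon_E=0$ otherwise. All these numbers are non-negative. We claim that
\begin{equation}\label{E:basic}
4d_\Pi+\epsilon_E+\textstyle\sum\epsilon_p\ \le\ 32-\deg_WN_0\ \le\ 6\dim\Pi+7 .
\end{equation}
The second inequality is \eqref{E:HM2}. For the first, take $h=h'+\xi h''$ and $\ell=\ell'+\xi\ell''$, with $h',\ell'\in V$ and $h'',\ell''\in W$ general, and let $\xi\to\infty$. The growth of $R_0^2$ is given by \eqref{E:chow}, and the factor of $E$ was found in Step 1. On components mapped into $\Pi$ nothing depends on $\xi$. On any other component of level $0$, we have $u_0=O(\xi^{-1})$ at the zeros of $h$ that stay away from $\Pi$. Each $\Pi$-branch $p$ attracts $k_p$ zeros. In a local coordinate $T$ they satisfy $|T|\sim\xi^{-1/k_p}$, and there $|u_0|\sim|T|^{\nu_p-1}$. Together they contribute $O(\xi^{\max(0,1-\nu_p)})$ to $\prod(1+u_0)$. This proves \eqref{E:basic}.

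Suppose that $2\le d_\Pi\le6$. Removing $E$ does not disconnect $X$, so some $\Pi$-branch outside $E$ meets a component other than $E$ that maps into $\Pi$. This branch is not free, and so $4d_\Pi+2\le6\dim\Pi+7$. Since \eqref{E:basic} also excludes $d_\Pi\geq 7$, we obtain
\begin{equation}\label{E:bounds}
d_\Pi\le2,\ 4,\ 5\qquad\text{when $\Pi$ is a line, a plane, a hyperplane.}
\end{equation}
In particular, $Z$ is non-degenerate and its multiplicities are at most $2$.

\smallskip
\emph{Step 3: planes.}
We exclude two configurations:
\begin{enumerate}
\item[(a)] $C_0$ contains a plane quartic whose plane $P$ does not contain the image of $E$;
\item[(b)] $Z$ is the sum of two double smooth conics, one of which spans $P$.
\end{enumerate}
In (a) we allow $E$ not to exist, and in (b) it cannot exist. Let $X_1$ be the part of $X$ over $P$ and let $X_2$ be the rest. Since $d_P=4$, \eqref{E:basic} shows that $x_E$ does not map to $P$, that exactly one $P$-branch $p$ outside $E$ is not free, and that $k_p=1$. So $p$ is the only branch of $X_2$ on $X_1$.

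By \eqref{E:bounds}, a double line of $Z_2$ cannot meet $P$. So either $Z_2$ is a double smooth conic, or Lemma \ref{L:sep}(3) applies. In both cases $Z_2$ lies in a plane $P'$, and $P\cap P'$ is a point $O$. Now $x_E$ does not map to $O$, and \eqref{E:basic} for $P'$ shows in the same way that $X_1$ has a single branch on $X_2$, transverse to $P'$. Thus $X_1\cap X_2$ is a node and $p_a(X_1)+p_a(X_2)=5$. Neither genus equals $2$, by Lemma \ref{L:sep}(1). To reach a contradiction it suffices to bound both by $3$, and the argument is the same for both.

If $Z_2$ is not a double smooth conic, then its multiple components are lines that miss $O$, and we use Lemma \ref{L:sep}(2). Suppose that it is a double smooth conic and that $p_a(X_2)\geq3$. Then $\nu_p\le0$. Since $p$ is not free, its component $A$ has positive level. The second branch of $X_2$ over $O$ is free, so it lies on another component, of level $0$. Hence $A\simeq\PP^1$. Locally at the node, $\X$ is $TT'=t^n$, and the level changes by $n(\nu_p-1)<0$ as we pass from $A$ to $X_1$. So all components meeting $A$ have lower level than $A$. The limits on $A$ of the forms in $V$ are then sections of $\omega_A$, not all zero. This is absurd.

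\smallskip
\emph{Step 4: $Z$ has no reduced component.}
Then $Z=2D$ with $D$ reduced, connected and non-degenerate of degree $4$. If $D$ is reducible, then it is a union of two conics or has a connected subcurve of degree $3$. Step 3 and \eqref{E:bounds} exclude these cases. So $D$ is a rational normal quartic, and $X$ is of type (III). The line bundles $\O(1)$ and $\omega$ on $\X$ have the same degree on each component of $X$, so all levels of $X$ are equal. They vanish by \eqref{E:center}, and the framing extends to $\X$.

\smallskip
\emph{Step 5: $Z$ has a reduced component.}
The reduced components have even total degree, hence degree at least $2$. Choose $m$ so that multiplication by $t^m$ defines a map $\O(1)\to\omega$ on $\cC^*$ whose restriction $\sigma\colon\O_{C^*}(1)\to\omega_{C^*}$ is non-zero. Reduced components have level at most $m$, so $m\ge0$ by \eqref{E:center}. If $\sigma$ is injective at a generic point of $C^*$, then it is bijective there. Comparing $\omega_\X$ with $\omega_{\cC^*}$ by means of the conductor, we see that the components of $X$ over this point have level $m$ if the point is reduced, and level greater than $m$ otherwise.

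The image of $\sigma$ is $\O(1)$ on a Cohen--Macaulay subcurve. Let $D$ be a connected component of this subcurve, so that $\O_D(1)\hookrightarrow\omega_D$. Let $n=\deg D$, and let the support of $D$ span $\Pi$. On a general hyperplane section $\Gamma$ of $D$, the residue pairing on $H^0(\O_\Gamma(1))$ is perfect. The image of $V$ is isotropic by the residue theorem. This image has dimension at least $\dim\Pi$, because $D$ is connected. It does not have dimension $1$, since that would mean $n=1$. Hence
\[
d_\Pi\ge n\ge2\max(2,\dim\Pi).
\]
By \eqref{E:bounds}, either $\Pi$ is a plane and $n=d_\Pi=4$, or $n=8$. In the first case, $\O_D(1)\hookrightarrow\omega_D$ gives $\chi(\O_D)\le-2$. So $D$ is a plane quartic, and all components over $\Pi$ have level at least $m\geq 0$. This contradicts Step 3.

Thus $\sigma$ is injective. It is an isomorphism, because both sheaves have $\chi=4$. By \eqref{E:center}, $m=0$. So $E$ does not exist, and free branches lie on reduced components. It remains to exclude the three cases of Lemma \ref{L:cases}; then $\cC=\cC^*$ is the required family. Case (C) is excluded by Step 3. In case (B) we have $d_P=4$ and $k_P\ge3$, so $\sum\epsilon_p\ge k_P+1\ge4$, contrary to \eqref{E:basic}.

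In case (A) we have $d_H=5$. Write $C^*=C_1\cup C_2$, where $C_1$ is supported over $H$ and $C_2$ maps to a cubic in the plane $P=\{l_1=l_2=0\}$. The line $H\cap P$ is not a component of $Z$, since (C) does not hold. Hence $e$ vanishes on $C_1$. The sequence $0\to\omega_{C_2}\to\O_{C^*}(1)\to\O_{C_1}(1)\to0$ gives $\chi(\O_{C_1})=\chi(\O_{C_2})-1$. So $C_1\cap C_2$ has length $3+2\chi(\O_{C_2})\ge3$, and it must be the whole divisor of $e$ on $C_2$. By Lemma \ref{L:conn}, no $H$-branch is free. The left side of \eqref{E:basic} is then $20+6>25$, a contradiction.
\end{proof}

\section{Geometry of semi-stable curves}\label{S:geometry}

In this section, semi-stability refers to \eqref{E:HM}. Call a $\Gm$-action on a curve \emph{essential} if its weight on $\lambda$ is non-zero. A curve with an essential action is $s$-semi-stable for at most one $s$.

\subsection{Main results}

\begin{theorem}\label{T:class}
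Let $C\in\U$ be $s$-semi-stable, where $41/5<s<9$, and suppose that $C$ has an essential $\Gm$-action. Then either $C$ specializes to a row of Table \ref{table} of slope $s$, or $C$ is of type \textup{(III)} and $s=44/5$.
\end{theorem}

\begin{theorem}\label{T:ss}
Every curve in Table \ref{table} has an essential $\Gm$-action and is semi-stable for the slope of its row. The same holds for the curve $x(w^2x+y^7)$ and $s=9$.
\end{theorem}

\subsection{Curves on cubic scrolls}
The \emph{Newton polygon} of an equation \eqref{E:scroll} is the convex hull of the exponents $(i,j)$ of $x^iy^j$ that occur in it. Put
\begin{equation}\label{E:tau}
\tau=\frac{9s-74}{5s-41}\ \text{ on the smooth scroll},\qquad\tau=\frac{11s-92}{5s-41}\ \text{ on the cone}.
\end{equation}
Both functions increase for $s>41/5$ and take the value $7/4$ at $s=9$.

\begin{lemma}\label{L:newton}
If a curve of type \textup{(II)} is $s$-semi-stable, then its Newton polygon contains $(\tau,\tau)$ in every coordinate system.
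\end{lemma}
\begin{proof}
Give $x,y$ weights $\bar x,\bar y$, give $z$ or $w$ weight $0$, and let $F$ have weight $\bar F$. By adjunction, $H^0(\omega^m)$ consists of the forms of degree $2m$ vanishing to order $m$ at $[0:0:1]$, respectively of the forms of weighted degree $3m$. In both cases it is twisted by the weight $m(\bar x+\bar y-\bar F)$. Summing weights, we find
\begin{align*}
\lambda&=9(\bar x+\bar y)-5\bar F,&\lambda_2&=43(\bar x+\bar y)-24\bar F&&\text{on the smooth scroll},\\
\lambda&=11(\bar x+\bar y)-5\bar F,&\lambda_2&=51(\bar x+\bar y)-24\bar F&&\text{on the cone}.
\end{align*}
So $L_s=\lambda_2-(13-s)\lambda$ has character $(5s-41)\bigl(\tau(\bar x+\bar y)-\bar F\bigr)$. A section of $nL_s$ therefore restricts to a polynomial in the coefficients of $F$, each of whose monomials has average exponent $(\tau,\tau)$.
\end{proof}

\subsection{Proofs of Theorems \ref{T:class} and \ref{T:ss}}

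\begin{proof}[Proof of Theorem \ref{T:class}]
The trigonal divisor has class $L_8$ on $\U$ (see \cite[\S4]{FS}), so $L_8$ is trivial on curves of type (I). Curves of type (III) are Chow semi-stable. So we may assume that $C$ is of type (II).

The action preserves the scroll, and we may take it to be diagonal. Then the Newton polygon is a point or a segment containing $(\tau,\tau)$, and $1\le\tau<7/4$. If $\tau=1$, then Lemma \ref{L:newton} shows that $f_2$ has distinct roots. So $C$ specializes to $z^3xy$ or $w^2xy$.

Let $\tau>1$. The segment does not lie on the diagonal, since that would give $\bar x+\bar y=\bar F=0$. So it has endpoints $(i,j)$ and $(i',j')$ with $i>j$ and $i'<j'$, and
\[
\tau=\frac{ij'-i'j}{(i-j)+(j'-i')}.
\]
By symmetry we may assume that $i+j\le i'+j'$, and then $i+j\le3$. On the smooth scroll, the values of $\tau$ in $(1,7/4)$ are as follows. Rows are indexed by $(i,j)$ and columns by $(i',j')$.
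\[
\begin{array}{c|ccccccc}
&(0,3)&(1,2)&(0,4)&(1,3)&(0,5)&(1,4)&(2,3)\\ \hline
(2,0)&6/5&4/3&4/3&3/2&10/7&8/5&-\\
(2,1)&3/2&3/2&8/5&5/3&5/3&-&-\\
(3,0)&3/2&3/2&12/7&-&-&-&-
\end{array}
\]
On the cone $(i,j)=(2,0)$. The possibilities are $(i',j')=(0,5)$ with $\tau=10/7$, and $(i',j')=(1,4)$ or $(0,8)$ with $\tau=8/5$.

If $F=z^2f_3$, then $f_3$ has distinct roots by Lemma \ref{L:newton}. In every other case, rescaling the variables turns $F$ into an equation of Table \ref{table}. The slopes are obtained by solving \eqref{E:tau}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ss}]
Each equation is an eigenvector for weights $\bar x,\bar y>0$ with $\bar F=\tau(\bar x+\bar y)$. The formulas for $\lambda$ above show that this action is essential.

We use the Kempf--Morrison criterion \cite{Kem,AFS1}: an unstable point is destabilized by a weighted flag invariant under its stabilizer. The standard basis of $V$ is
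\[
(a,b,c,d,e)=(x^2,xy,y^2,xz,yz),\qquad\text{respectively}\qquad(x^3,x^2y,xy^2,y^3,w).
\]
The diagonal automorphisms of each curve act on this basis by five distinct characters, except in rows $25/58$ and $8/17$ on the smooth scroll. (For $z^2(x^3+y^3)$, use also the cube roots of unity acting on $x$.) In those two rows only $c$ and $d$ have the same $\Gm$-weight.

Put $\beta=\theta/(1-\theta)$ and $\gamma=(16-6\beta)/5$. For $s\le44/5$, condition \eqref{E:HM} asks for $r\in\St(R)$ and $q\in\St(\Lambda)$ with
\begin{equation}\label{E:rq}
r-\beta q=\gamma\one .
\end{equation}
The polytope $\St(R)$ contains those of the monomial curves at the vertices of the Newton polygon, and it is additive on cycles. A conic has the states $(2,0,2)$ and $(1,2,1)$. A twisted cubic has the states $(3,0,0,3)$ and $(1,2,2,1)$.

\smallskip
\emph{The smooth scroll, standard basis.}
Here $\beta=26-15\tau$ and $\gamma=18\tau-28$. The monomial $x^iy^jz^k$ consists of the lines with coordinates $(c,e)$, $(a,d)$, $(d,e)$, taken $i$, $j$, $i+j-2$ times, and of the conic with coordinates $(a,b,c)$, taken $k$ times. The net is $\langle ac-b^2,\,ae-bd,\,be-cd\rangle$. Averaging to $i=j=\tau$ and $k=5-2\tau$, we obtain the states
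\[
r=(\tau+2k-u,\ 2u,\ \tau+2k-u,\ 3\tau-2,\ 3\tau-2),\qquad q=(v,\,4-2v,\,v,\,1,\,1)
\]
for $0\le u\le k$ and $0\le v\le2$. The last two entries of $r-\beta q$ equal $\gamma$, and the sum of all entries is $5\gamma$. So it suffices to make the second entry equal to $\gamma$. This is possible if $-4\beta\le\gamma\le10-4\tau$, which holds for $\tau\le19/11$. In the table $\tau\le12/7<19/11$.

\smallskip
\emph{The cone.}
Here $\beta=(8-5\tau)/3$, $\gamma=2\tau$ and $k=(8-2\tau)/3$. In the same way we obtain
\[
r=(\tau+3k-2u,\ 2u,\ 2u,\ \tau+3k-2u,\ 2\tau),\qquad q=(v,\,3-v,\,3-v,\,v,\,0)
\]
for $0\le u\le k$ and $0\le v\le2$. Now \eqref{E:rq} is solvable if $-3\beta\le\gamma\le2k-\beta$. This holds for $1\leq\tau\le8/5$, as required.

\smallskip
\emph{The two exceptional rows.}
We must also check bases $(a,b,c',d',e)$, where $c'\in\langle c,d\rangle$ is determined by the flag and $d'\in\langle c,d\rangle$ may be chosen general. We may assume that $c'$ is proportional to neither $c$ nor $d$. Adding the third and fourth coordinates projects each state polytope onto a polytope that does not depend on $c',d'$. So we can lift the projections of the solution $(r,q)$ found above.

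Both $c$ and $d$ involve both $c'$ and $d'$. Hence the sum $q_c+q_d$ can be divided arbitrarily between $c'$ and $d'$, and it suffices to lift $r$ so that $r_{c'},r_{d'}\ge\gamma$. For $\tau=4/3$ we have $\gamma=-4$, and any lift will do.

For $\tau=5/3$ we have $\gamma=2$ and $r_c+r_d\ge4$. On each component, $c$ and $d$ are proportional. So the contribution of a component to $r_c+r_d$ can be placed on either of $c',d'$ that does not vanish on it. The curve contains the lines with coordinates $(a,d)$ and $(d,e)$, and $c'$ vanishes on neither. Place their contributions on $c'$ and all the others on $d'$. Then $r_{c'}=2$ and $r_{d'}\ge2$.

\smallskip
\emph{The curve $x(w^2x+y^7)$.}
This is the union of a line and a rational septic. After scaling the basis, a form $h$ restricts to a fixed multiple of $(h_e+h_dT)T^{-3}dT$ on the line. On the septic it restricts to $g(T)T^{-3}dT$, where
\[
g=h_e+h_dT+h_cT^3+h_bT^5+h_aT^7 .
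\]
Order the coordinates as $(e,d,c,b,a)$. The finest and coarsest subdivisions of $\{0,1,3,5,7\}$ give the states $(1,3,4,4,2)$ and $(7,0,0,0,7)$ of the Chow form of the septic. The finest also gives the state $(0,3,4,4,1)$ of $\operatorname{disc}(g)$; see \cite[Chapters 8 and 12]{GKZ}. By \eqref{E:N}, the part of $N$ of degree $24$ is a non-zero multiple of $h_e^3\cdot h_e^3h_a^6\operatorname{disc}(g)$. Using two states of $R^2$ and one of this part, we find that $\St(N)$ contains
\[
\tfrac58(4,8,8,8,4)+\tfrac18(16,2,0,0,14)+\tfrac14(6,3,4,4,7)=6\cdot\one .
\]
This is \eqref{E:HM} for $s=9$.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

By Theorem \ref{T:ss}, openness and convexity, the general curve satisfies \eqref{E:HM} for all $s\in[33/4,9]$. Its net is semi-stable \cite{FS}, so the same is true for $41/5<s<33/4$. We first compare \eqref{E:HM} with the definition in the introduction.

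\begin{prop}\label{P:compare}
Let $41/5<s\le9$. Put $Y=Y_1$ if $s\le44/5$ and $Y=Y_2$ otherwise. In sufficiently divisible degrees, the section rings of $L_s$ on $\Mst_5$ and on $\U$ both equal the ring of invariants on $Y$. If $s\ne44/5,\,9$, then the semi-stable locus $Y^{ss}$ is a $\operatorname{PGL}(V)$-torsor, respectively a $\GL(V)$-torsor, over an open substack of $\U$.
\end{prop}

\begin{proof}
A curve of type (I) or (II) in $\PP^4$ is determined by its net and its cycle. By Theorem \ref{T:Y1} and Zariski's main theorem, the semi-stable such curves map isomorphically onto $Y_1^{ss}$.

Let $44/5<s<9$. The map $\widetilde U\to Y_2$ is birational. Indeed, $[N]$ determines the embedded curve, and the polar part of $N/R^2$ along $R=0$ determines the scale of the framing. By Theorem \ref{T:Y2}, this map satisfies the existence part of the valuative criterion over $Y_2^{ss}$. The extension is unique. It must be $\cC$ or $\X$, and both can occur only if $C_0$ has no reduced component, in which case $C_0$ is unstable by \eqref{E:lowest}. So the map is proper over $Y_2^{ss}$.

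Consider a complete curve in a fiber of this map. Then $\lambda$ and $\kappa$ have degree zero on it. If it parameterizes embedded curves, it is therefore contracted in the Hilbert scheme, and it lies in a $\Gm$-orbit of framings. Otherwise it lies in the quasi-affine space of framed double covers of a fixed rational normal quartic. Both are impossible. So the map is an isomorphism over $Y_2^{ss}$.

Now let $s$ be arbitrary. Let $Y^\circ\subset Y^{ss}$ be the semi-stable locus for $s$, or for $s-\epsilon$ if $s=44/5$ or $9$. Let $A$, $B$, $B^\circ$ be the section rings of $L_s$ formed from invariants on $Y$, from sections on $\U$, and from invariants on $Y^\circ$. Since type (III) has codimension $3$, we have $A\subset B\subset B^\circ$. The ring $A$ has no base points on $Y^\circ$, whose quotient is projective. So $B^\circ$ is integral over $A$. Since $Y$ is normal, $A=B=B^\circ$.

By Corollary \ref{C:U}, $\U$ and $\Mst_5\smallsetminus(\Delta_1\cup\Delta_2)$ agree outside codimension $2$. The divisors $\Delta_1$ and $\Delta_2$ are covered by curves on which $(\lambda,\delta_0,\delta_1,\delta_2)$ has degrees $(1,12,-1,0)$ and $(3,30,0,-1)$, respectively \cite[\S4]{FS}. On them $L_s$ has the negative degrees $s-11$ and $3s-29$. Intersecting with these curves shows that a section of $nL_s$ over $\U$ has no pole along $\Delta_1$ or $\Delta_2$.
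\end{proof}

In particular, \eqref{E:HM} describes $\alpha$-semi-stability for all curves that map to $Y$.

\begin{lemma}\label{L:endpoint}
Let $C$ be of type \textup{(I)} or \textup{(II)}, and let $41/5<s_0<9$. Then $s_0$ is an endpoint of the interval on which $C$ is semi-stable if and only if $C$ specializes to a row of slope $s_0$.
\end{lemma}

\begin{proof}
Suppose that $C$ specializes to a curve $C'$ in such a row. By Theorem \ref{T:ss}, a section $\sigma_0$ of a multiple of $L_{s_0}$ does not vanish at $C'$, hence not at $C$. Suppose that $C$ is semi-stable on both sides of $s_0$. A suitable product of sections then gives a section $\sigma$ of a multiple of $L_{s_0}$ that vanishes at $C'$ but not at $C$. After taking powers, $\sigma/\sigma_0$ is a regular function near $C'$. It is constant on the closure of the point $C$, a contradiction.

Conversely, let $s_0$ be an endpoint. First exclude the case where $s_0=44/5$ is the upper endpoint. Then some one-parameter subgroup has weight zero at $s_0$ and destabilizes $C$ for nearby $s$ on one side. The limit of $C$ is $s_0$-semi-stable. By Theorem \ref{T:Y1} and Proposition \ref{P:compare}, it is a curve in $\U$ with an essential action, and it is not of type (III) if $s_0=44/5$. We conclude by Theorem \ref{T:class}.

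Now let $44/5$ be the upper endpoint. By \eqref{E:HM}, there is a weight vector $\rho$ with $\tr\rho<0$ whose maximum on $\St(N)$ is $32m$, where $m=\frac15\tr\rho$. Its normalized Chow weight is zero. So the flat limit $C'$ of $C$ is Chow semi-stable, hence of type (I) or (II). If the action of $\rho$ on $C'$ is essential, we are done.

Otherwise $\lambda$ and $\kappa$ have weight zero, and the natural action on $H^0(\omega_{C'})$ is $\rho-m\one$. The monomials of $N(C')$ then occur in $N(C)$ and have weight zero for $\rho-m\one$. By \eqref{E:lowest}, one of them has $\rho$-weight $(32-j)m$. Since $m<0$, this forces $j=0$. As in Step 4 of Theorem \ref{T:Y2}, the cycle of $C'$ is $2D$ with $D$ connected and non-degenerate of degree $4$. A reducible $D$ is excluded by \eqref{E:chow}. So $D$ is a rational normal quartic.

The closure of the $\SL(2)$-orbit of $C'$ in the Hilbert scheme contains a Borel-fixed point $C''$. It has the same cycle, so it is of type (I) or (II). The quadrics through $D$ form the representation $\Sym^4\CC^2\oplus\CC$, which contains no invariant net. So the torus of $\SL(2)$ acts on $G(C'')$ with non-zero weight and on $R(C'')$ with weight zero. This action is essential, and Theorem \ref{T:class} applies to $C''$.
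\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MT1}]
On curves of type (I), $L_8$ is trivial and $L_s$ is a positive multiple of the Pl\"ucker class. These curves fill the Grassmannian outside codimension $2$. So a semi-stable curve has a semi-stable net. Conversely, invariants of nets give sections of multiples of $L_{33/4}$ \cite[Main Theorem 3]{FS}. Multiplying by the equation of the trigonal divisor, we see that a curve with semi-stable net is semi-stable for all $8<s\le33/4$.

The trigonal divisor is covered by curves of slope $33/4$ \cite[\S4]{FS}. So all curves of type (II) are unstable for $s<33/4$. Parts (1) and (2) now follow from Lemma \ref{L:endpoint} and the finiteness of the set of chambers.

On curves of type (III), $L_{44/5}$ is torsion and $\lambda$ is a positive multiple of the hyperplane class of $\PP^{12}$ \cite{CH}. So sections of multiples of $L_s$ restrict to invariants of $f$ whose degree is a positive multiple of $s-44/5$. Hence no curve of type (III) is semi-stable for $s<44/5$. All of them are semi-stable for $s=44/5$.

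For $44/5<s<9$, the semi-stable curves of type (III) form the preimage of an open subset of the GIT quotient of $\PP^{12}$. This subset is non-empty, because $\lambda$ is semi-ample on $\Mst_5$. It is projective, because by Proposition \ref{P:compare} it is the good moduli space of a closed substack of a projective GIT quotient stack. So it is the whole quotient, which proves (3).
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MT2}]
For $\alpha<14/33$, Main Theorem \ref{MT1} shows that $\U(\alpha)$ is the stack of semi-stable nets, and $\M_5(\alpha)$ is independent of $\alpha$ by \cite{FS}. So we may assume that $s>41/5$. All assertions except local planarity then follow from Proposition \ref{P:compare}, Corollary \ref{C:U} and Main Theorem \ref{MT1}(3).

Semi-stable curves of type (I) are locally planar by \cite[Main Theorem 1]{FS}. Curves of type (III) and curves on the smooth scroll lie on smooth surfaces. A semi-stable curve on the cone has $f_2\ne0$ by Lemma \ref{L:newton}. So it is Cohen--Macaulay of multiplicity $2$ at the vertex, hence planar there.
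\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MT3}]
By Main Theorem \ref{MT1}, the stack $\U(\alpha)$ is locally constant away from the listed values. By Main Theorem \ref{MT2}, there are no other critical values.

Let $\alpha_c$ be a listed value and let $s_0$ be its slope. Theorem \ref{T:ss} provides a curve $C\in\U(\alpha_c)$ with an essential action. Sections of multiples of $L_{s_0}$ define a morphism $\pi\colon\U(\alpha_c)\to\M_5(\alpha_c)$. Suppose that a slope $s\in[33/4,9]$ different from $s_0$ defines the same rational map.

The class $L_s=L_{33/4}+(s-33/4)\lambda$ is moving on $\U$, by \cite[Main Theorem 3]{FS} and the semi-ampleness of $\lambda$ on $\Mst_5$. So a multiple of $L_s$ agrees with a pullback under $\pi$ outside codimension $2$. Since $\U(\alpha_c)$ is smooth, they agree everywhere. Thus the automorphisms of $C$ act trivially on multiples of both $L_s$ and $L_{s_0}$, hence on a multiple of $\lambda$. This contradicts the choice of $C$, so $\alpha_c$ is critical.
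\end{proof}

\end{document}
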